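\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fix}{\operatorname{Fix}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\title{Finite groups acting on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

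\begin{document}

\begin{abstract}
We prove that in every dimension only finitely many finite groups act faithfully and
symplectically on compact hyperk\"ahler manifolds, and we bound their orders explicitly.
Consequently, automorphism groups of compact K\"ahler holomorphic symplectic manifolds of
a given dimension are uniformly Jordan. No assumption is made on the deformation type or
on the Betti numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Complex tori, Calabi--Yau manifolds and hyperk\"ahler manifolds are the building blocks of
compact K\"ahler manifolds with vanishing first Chern class \cite{Beauville1}. Here a
\emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ such that
$H^0(X,\Omega_X^2)$ is spanned by a symplectic form $\sigma$. An automorphism of $X$ is
\emph{symplectic} if it preserves $\sigma$.

In dimension two these manifolds are the K3 surfaces, whose finite symmetry groups are well
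understood. Nikulin \cite{Nikulin} found the abelian groups that act on them symplectically.
In particular, he showed that a symplectic automorphism of finite order has order at most $8$.
The general case is due to Mukai.

\begin{theorem}[\cite{Mukai}]
A finite group acts faithfully and symplectically on some K3 surface if and only if it embeds
into the Mathieu group $M_{23}\subset M_{24}$ with at least five orbits on $24$ letters.
The order of such a group is at most $960$.
\end{theorem}

In higher dimensions, results of this kind have been obtained one deformation type at a time.
For instance, deformations of Hilbert squares of K3 surfaces were treated by Camere
\cite{Camere}, Mongardi \cite{Mongardi}, and H\"ohn and Mason \cite{HM}. This leaves the
following basic problem.

\begin{question}\label{question}
Is the order of a finite group of symplectic automorphisms of a hyperk\"ahler manifold
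bounded in terms of the dimension?
\end{question}

A related problem concerns the Jordan property. By Prokhorov and Shramov \cite{PS} and Birkar
\cite{Birkar}, a finite group acting faithfully on a rationally connected variety has an
abelian subgroup whose index is bounded in terms of the dimension. One would like to know the
same for varieties with trivial canonical class (cf.\ the discussion in \cite{EJM}). For
abelian $p$-groups, Koll\'ar and Zhuang \cite{KZ} bounded the number of generators whenever
$\chi(\OOO_X)\neq 0$.

The usual approach to Question~\ref{question} goes through the lattice $H^2(X,\ZZ)$. The
kernel of the action of $\Aut(X)$ on this lattice is finite \cite{Huybrechts} and does not
change under deformations \cite{HT}. Together with Minkowski's theorem, this gives a bound
within each deformation type. So the answer is positive, without an explicit bound, for any
class of manifolds known to contain finitely many deformation types, such as those with a
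Lagrangian fibration \cite{EFGMS}. We answer the question in general, by a method that needs
no information about deformation types. Put
\[
B(n)=2\pi\sqrt{n+1}\,(30n)^{3(n-1)/2}.
\]

\begin{theorem}\label{theorem:main}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$, and let $G$ be a finite group of
symplectic automorphisms of $X$. Then the following assertions hold.
\begin{enumerate}
\item\label{main:1} Every element of $G$ has order at most $B(n)^n$, and every element of
prime power order has order at most $B(n)$.
\item\label{main:2} The order of $G$ divides $C(n)=\big(\lfloor B(n)\rfloor!\big)^{30n^2}$.
\end{enumerate}
\end{theorem}

The theorem applies to every finite perfect subgroup of $\Aut(X)$, since such a group acts
trivially on $\CC\sigma$. Hence only finitely many non-abelian simple or quasi-simple groups
occur in each dimension. It also applies to the group of automorphisms that act trivially on
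$H^2(X,\ZZ)$. For arbitrary finite groups we obtain

\begin{corollary}\label{corollary:Jordan}
Let $X$ be a compact K\"ahler manifold, and let $G\subset\Aut(X)$ be a finite subgroup.
\begin{enumerate}
\item\label{Jordan:1} If $X$ is hyperk\"ahler of dimension $2n$, then $G$ has a cyclic
subgroup of index at most $C(n)$.
\item\label{Jordan:2} If a finite \'etale cover of $X$ carries a holomorphic symplectic form,
then $G$ has an abelian subgroup whose index is bounded in terms of $\dim X$.
\end{enumerate}
\end{corollary}

The proof uses the holomorphic Lefschetz formula, as the proofs for K3 surfaces do. For a
symplectic automorphism of finite order, this formula writes $n+1$ as a sum over the
components of the fixed locus. On a K3 surface the fixed points of a non-trivial automorphism
of this kind are isolated, and all terms are visibly positive. In general the terms involve
Chern numbers of unknown manifolds and bundles. We show that they are nevertheless
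non-negative, and that each term dominates all the Chern numbers that enter it
(Theorem~\ref{theorem:local}). The reason is that the integrand is a Gaussian average of top
powers of $2$-forms whose eigenvalues come in opposite pairs.

Our constants are surely far from optimal, although $\lfloor B(1)\rfloor=8$ is Nikulin's
bound. In two cases the same method gives much more.

\begin{theorem}\label{theorem:primes}
Let $g$ be a symplectic automorphism of prime order $p$ of a hyperk\"ahler manifold of
dimension $2n$.
\begin{enumerate}
\item\label{primes:1} If $g$ has an isolated fixed point, then
$p\leqslant 47\sqrt{n+1}\,\big(n\log(2n)+2\big)$.
\item\label{primes:2} If $n=2$, then $p\leqslant 11$.
\end{enumerate}
\end{theorem}

For deformations of Hilbert squares of K3 surfaces, assertion~(\ref{primes:2}) is due to
Mongardi \cite{Mongardi}. We do not bound the orders of non-symplectic automorphisms. Our
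argument does not cover finite groups of birational transformations that are not biregular,
nor Calabi--Yau manifolds of dimension at least three.

The following examples show what cannot be improved.

\begin{example}
Let $A$ be an abelian surface, and let $K_n(A)$ be the generalized Kummer manifold of
dimension $2n\geqslant 4$. Translations by points of order dividing $n+1$ and the involution
$-1$ generate a group $(\ZZ/(n+1))^4\rtimes\ZZ/2$ of symplectic automorphisms of $K_n(A)$.
Thus the bounds in Theorem~\ref{theorem:main} have to grow with $n$.
\end{example}

\begin{example}[\cite{Mongardi}]
The variety of lines on the cubic fourfold
\[
x_0^3+x_1^2x_2+x_2^2x_3+x_3^2x_4+x_4^2x_5+x_5^2x_1=0
\]
has a symplectic automorphism of order $11$. Hilbert squares of K3 surfaces provide the orders
$2$, $3$, $5$ and $7$. So Theorem~\ref{theorem:primes}(\ref{primes:2}) is sharp.
\end{example}

\section{Preliminaries}

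\subsection{Notation}
Manifolds are connected, and dimensions are complex. We use the following notation:
\begin{itemize}
\item $\Fix(g)$ is the fixed locus of an automorphism $g$;
\item $\EE$ is the expectation of a random variable;
\item for a vector bundle $E$ with Chern roots $x_1,\dots,x_r$, we define its Segre classes
$s_j(E)$ by
\[
s(a,E)=\sum_{j\geqslant 0}a^js_j(E)=\prod_{\nu=1}^r\frac{1}{1-ax_\nu}.
\]
\end{itemize}
The Chern classes of $E$ are polynomials with integer coefficients in the $s_j(E)$, and
conversely.

\subsection{Invariant metrics}\label{subsection:metrics}
Let $X$ be a hyperk\"ahler manifold of dimension $2n$, and let $G$ be a finite group of
symplectic automorphisms of $X$. We recall some facts from \cite{Beauville1}. The algebra
$H^*(X,\OOO_X)$ is generated by $\bar\sigma$. So $G$ acts on it trivially, and
$\chi(\OOO_X)=n+1$.

Choose a $G$-invariant K\"ahler class. By \cite{Yau}, it contains a unique Ricci-flat K\"ahler
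metric, which is therefore $G$-invariant. This metric has holonomy $\operatorname{Sp}(n)$. It
is a \emph{hyperk\"ahler metric}, that is, it is K\"ahler for three complex structures $I$,
$J$, $K$ with $IJ=-JI=K$. Here $I$ is the given complex structure, and after scaling $\sigma$
the K\"ahler forms satisfy $\sigma=\omega_J+i\omega_K$. Hence $G$ preserves $I$, $J$ and $K$.
For every $I'=aI+bJ+cK$ with $a^2+b^2+c^2=1$, the complex manifold $(X,I')$ is again
hyperk\"ahler, and $G$ acts on it holomorphically.

The \emph{rank} of a finite abelian group is its minimal number of generators.

\begin{theorem}[{\cite[Corollary~9]{KZ}}]\label{theorem:KZ}
Let an abelian $p$-group of rank $r$ act faithfully on a smooth complex projective variety $Y$
with $\chi(\OOO_Y)\neq 0$. Then
\[
r\leqslant \nu_p\big(\chi(\OOO_Y)\big)+\frac{p}{p-1}\dim Y,
\]
where $\nu_p$ is the $p$-adic valuation.
\end{theorem}

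\begin{corollary}\label{corollary:rank}
Every abelian subgroup of $G$ has rank at most $5n$.
\end{corollary}

\begin{proof}
Since $\log_2(n+1)+4n\leqslant 5n$, it is enough to find $I'$ such that $(X,I')$ is
projective. This is standard. Take a harmonic $2$-form $\ell$ that is close to $\omega_I$ and
has rational cohomology class. Its orthogonal projection to the span of $\omega_I$, $\omega_J$,
$\omega_K$ is a positive multiple of $\omega_{I'}$ for some $I'$ close to $I$. The
$(2,0)$-part of $\ell$ with respect to $I'$ is harmonic, so it is a multiple of the symplectic
form of $(X,I')$. It vanishes, because $\ell$ is orthogonal to this form. Thus $\ell$ is a
$(1,1)$-form on $(X,I')$. It is positive, being close to $\omega_{I'}$, and Kodaira's
embedding theorem applies.
\end{proof}

\subsection{Gaussian vectors}
A \emph{standard Gaussian vector} in a Hermitian space of dimension $r$ is a random vector
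$\varphi$ with density $\pi^{-r}e^{-|\varphi|^2}$. For a small $r\times r$ matrix $A$, one has
\begin{equation}\label{equation:Wick}
\EE\exp\langle A\varphi,\varphi\rangle=\det(1-A)^{-1}.
\end{equation}
Degree by degree, this is a polynomial identity in the entries of $A$. So it remains true when
these entries are nilpotent elements of a commutative $\CC$-algebra.

Let $Q$ be a real polynomial of degree at most $e$ in Gaussian variables. Nelson's
hypercontractive inequality gives $\|Q\|_4\leqslant 3^{e/2}\|Q\|_2$, where
$\|Q\|_q^q=\EE|Q|^q$ (see \cite[Chapter~5]{Janson}). H\"older's inequality gives
$\|Q\|_2^2\leqslant\|Q\|_1^{2/3}\|Q\|_4^{4/3}$. Therefore
\begin{equation}\label{equation:Nelson}
\|Q\|_2\leqslant 3^e\|Q\|_1.
\end{equation}

\begin{lemma}\label{lemma:Gauss}
Let $\varphi_1,\dots,\varphi_l$ be independent standard Gaussian vectors in spaces of
dimensions $r_1,\dots,r_l\in\{1,\dots,r\}$. Let $Q=\sum_\alpha Q_\alpha$, where $\alpha$ runs
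over multi-indices with $\alpha_1+\dots+\alpha_l=d$, and $Q_\alpha$ is a real polynomial that
is homogeneous of degree $2\alpha_j$ in the real coordinates of $\varphi_j$ for each $j$.
Suppose that $Q\geqslant 0$ everywhere. Then for every $\alpha$ one has
\[
|\EE Q_\alpha|\leqslant 9^d\,r^{d/2}\,\EE Q.
\]
\end{lemma}

\begin{proof}
The variable $t_j=|\varphi_j|^2$ is independent of the direction of $\varphi_j$, and has
density proportional to $t^{r_j-1}e^{-t}$. Thus $\EE t_j^a=(r_j)_a$, where
$(r_j)_a=r_j(r_j+1)\cdots(r_j+a-1)$. Let $L_j$ be the monic Laguerre polynomial of degree
$\alpha_j$ for this density. It is orthogonal to polynomials of smaller degree, and
\[
\EE\big(t_j^{\alpha_j}L_j(t_j)\big)=\EE\big(L_j(t_j)^2\big)
=\alpha_j!\,(r_j)_{\alpha_j}\leqslant(\alpha_j!)^2r^{\alpha_j}.
\]
Put $L=\prod L_j(t_j)$ and $\alpha!=\prod\alpha_j!$. Each $Q_\beta$ is the product of
$\prod t_j^{\beta_j}$ and a function of the directions. If $\beta\neq\alpha$, then
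$\beta_j<\alpha_j$ for some $j$, so that $\EE(Q_\beta L)=0$. Hence
$\EE(QL)=\alpha!\,\EE Q_\alpha$. Since $\|L\|_2\leqslant\alpha!\,r^{d/2}$, we get
$|\EE Q_\alpha|\leqslant r^{d/2}\|Q\|_2$. Now apply \eqref{equation:Nelson} with $e=2d$, and
note that $\|Q\|_1=\EE Q$.
\end{proof}

\section{Segre numbers}

In this section $F$ is a compact manifold of dimension $2k$ with a hyperk\"ahler metric and
complex structures $I$, $J$, $K$. It need not be simply connected. We regard it as a complex
manifold by means of $I$, and write $\omega=\omega_I$.

\begin{definition}[cf.\ \cite{Verbitsky}]
A Hermitian holomorphic vector bundle on $F$ is \emph{hyperholomorphic} if the curvature $R$
of its Chern connection satisfies $R(Ju,Jv)=R(u,v)$ for all tangent vectors $u$ and $v$.
\end{definition}

\begin{lemma}\label{lemma:sign}
Let $\eta$ be a real $J$-invariant $(1,1)$-form on a tangent space of $F$. Then
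$(-1)^k\eta^{2k}$ is a non-negative multiple of $\omega^{2k}$.
\end{lemma}

\begin{proof}
Write $\eta(u,v)=\omega(Au,v)$, where $A$ is a Hermitian operator on $\CC^{2k}$. Then
$\eta^{2k}=\det(A)\,\omega^{2k}$. Since $J^*\omega=-\omega$ and $J^*\eta=\eta$, we have
$AJ=-JA$. So $J$ interchanges the eigenspaces of $A$ with eigenvalues $\lambda$ and
$-\lambda$. Hence either $\det A=0$, or exactly $k$ eigenvalues are negative.
\end{proof}

Segre forms of a Hermitian bundle are averages of powers of the curvature over its fibres. This
is the usual way to prove their positivity for Griffiths positive bundles (see \cite{Guler}).
We combine it with Lemmas~\ref{lemma:Gauss} and~\ref{lemma:sign}.

\begin{proposition}\label{proposition:Segre}
Let $E_1,\dots,E_l$ be non-zero hyperholomorphic bundles on $F$ of rank at most $2n$, not
necessarily distinct, and let $a_1,\dots,a_l$ be real numbers. Then for every multi-index
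$\alpha$ with $\sum\alpha_j=2k$, one has
\[
(-1)^k\int_F\prod_{j=1}^l s(a_j,E_j)\geqslant
\frac{\prod_j|a_j|^{\alpha_j}}{(162n)^k}\,
\Big|\int_F\prod_{j=1}^l s_{\alpha_j}(E_j)\Big|.
\]
In particular, the left hand side is non-negative.
\end{proposition}

\begin{proof}
Let $R_j$ be the curvature of $E_j$, and put $\Theta_j=\frac{i}{2\pi}R_j$. The class
$s(a,E_j)$ is represented by the form $\det(1-a\Theta_j)^{-1}=\sum_m a^ms_m(\Theta_j)$.

Fix a point of $F$, and take independent standard Gaussian vectors $\varphi_j$ in the fibres
of the bundles $E_j$ at this point. Then
$\eta_j=\langle\Theta_j\varphi_j,\varphi_j\rangle$ is a real $J$-invariant $(1,1)$-form. For
$\sum\beta_j=2k$, define real polynomials $Q_\beta$ in $\varphi_1,\dots,\varphi_l$ by
\[
Q_\beta\,\omega^{2k}=(-1)^k\prod_j\frac{(a_j\eta_j)^{\beta_j}}{\beta_j!}.
\]
Their sum $Q$ satisfies
\[
Q\,\omega^{2k}=\frac{(-1)^k}{(2k)!}\Big(\sum_j a_j\eta_j\Big)^{2k},
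\]
so that $Q\geqslant 0$ by Lemma~\ref{lemma:sign}. By \eqref{equation:Wick} and independence,
we have
\[
(\EE Q_\beta)\,\omega^{2k}=(-1)^k\prod_j a_j^{\beta_j}s_{\beta_j}(\Theta_j).
\]
Lemma~\ref{lemma:Gauss} with $d=2k$ and $r=2n$ gives
$|\EE Q_\alpha|\leqslant(162n)^k\,\EE Q$. This holds at every point of $F$. Integrating
against $\omega^{2k}$, we get the assertion.
\end{proof}

\section{Fixed loci}\label{section:fixed}

\subsection{The Lefschetz formula}\label{subsection:Lefschetz}
Let $g$ be a symplectic automorphism of finite order of a hyperk\"ahler manifold $X$ of
dimension $2n$. Choose a $g$-invariant metric as in \S\ref{subsection:metrics}. Let $F$ be a
connected component of $\Fix(g)$. It is a totally geodesic submanifold whose tangent spaces are
preserved by $I$, $J$ and $K$. So the induced metric on $F$ is hyperk\"ahler. Write
$\dim F=2k$.

The differential of $g$ is a parallel unitary automorphism of the holomorphic tangent bundle
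$T_X|_F$. It gives a parallel holomorphic decomposition
\[
T_X|_F=\bigoplus_{\theta\in[0,2\pi)}E_\theta,
\]
where $g$ acts on $E_\theta$ by $e^{i\theta}$. Here $E_0=T_F$, and the remaining summands add
up to the normal bundle $N_F$. The form $\sigma$ is non-degenerate on $E_0$ and on $E_\pi$,
and identifies $E_{2\pi-\theta}$ with the dual of $E_\theta$ for $\theta\neq 0$. In
particular, $\det T_F$ and $\det N_F$ are trivial, and the eigenvalues of $g$ on $N_F$ form
$n-k$ pairs $(\lambda,\lambda^{-1})$.

Every $E_\theta$ is hyperholomorphic. Indeed, its curvature is a restriction of the Riemannian
curvature $R$ of $X$. Since $J$ is parallel, we have
\[
\langle R(Ju,Jv)z,w\rangle=\langle R(z,w)Ju,Jv\rangle
=\langle R(z,w)u,v\rangle=\langle R(u,v)z,w\rangle.
\]

The holomorphic Lefschetz formula \cite[Theorem~4.6]{AS} reads
\begin{equation}\label{equation:Lefschetz}
n+1=\sum_F c_F(g),\qquad
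c_F(g)=\int_F\frac{\operatorname{td}(F)}{\prod_{\theta\neq0}\prod_x(1-e^{-i\theta-x})},
\end{equation}
where $x$ runs over the Chern roots of $E_\theta$. Put
\[
D_F(g)=\det\big(1-g|_{N_F}\big)
=\prod_{\theta\neq 0}\big(2\sin(\theta/2)\big)^{\operatorname{rk}E_\theta}>0.
\]

\begin{definition}
A \emph{Segre number} of $(F,g)$ is an integer of the form
\[
\int_F s_{\alpha_1}(E_{\theta_1})\cdots s_{\alpha_q}(E_{\theta_q}),
\]
where $\alpha_j\geqslant 1$, $\sum\alpha_j=2k$, and the bundles $E_{\theta_j}$ are non-zero
and not necessarily distinct. If $F$ is a point, its only Segre number is $1$. We say that $F$
is \emph{essential} if some Segre number of $(F,g)$ is non-zero.
\end{definition}

The number $c_F(g)$ is a linear combination of Segre numbers of $(F,g)$. So, by
\eqref{equation:Lefschetz}, the locus $\Fix(g)$ always has an essential component.

\begin{theorem}\label{theorem:local}
For every component $F$ of $\Fix(g)$ and every Segre number $S$ of $(F,g)$, one has
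\[
\frac{|S|}{(30n)^{3k}\,D_F(g)}\leqslant c_F(g)\leqslant n+1.
\]
\end{theorem}

\begin{proof}
It is enough to prove the first inequality. Indeed, it shows that all terms of the sum in
\eqref{equation:Lefschetz} are non-negative, which implies the second. We expand the integrand
into an infinite product, as in the loop space description of index densities \cite{Atiyah}.

We have
\[
1-e^{-i\theta-x}=i\,e^{-(i\theta+x)/2}\cdot 2\sin\frac{\theta-ix}{2}.
\]
The bundle $N_F$ has $2(n-k)$ Chern roots. Their sum is zero, and the sum of the corresponding
angles is $2\pi(n-k)$. Hence the product of the factors $i\,e^{-(i\theta+x)/2}$ equals $1$.
Similarly, since $c_1(F)=0$, the class $\operatorname{td}(F)$ is the product of
$(x/2)/\sinh(x/2)$ over the Chern roots of $E_0$. Now we use Euler's products
\begin{align*}
\frac{\sin((\theta-ix)/2)}{\sin(\theta/2)}
&=\lim_{M\to\infty}\prod_{|m|\leqslant M}\Big(1-\frac{ix}{\theta+2\pi m}\Big),\\
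\frac{\sinh(x/2)}{x/2}
&=\lim_{M\to\infty}\prod_{0<|m|\leqslant M}\Big(1-\frac{ix}{2\pi m}\Big).
\end{align*}
They converge locally uniformly in $x$, so their Taylor coefficients converge.

Let $\Sigma_M$ be the set of pairs $(\theta,m)\neq(0,0)$ with $E_\theta\neq 0$, $m\in\ZZ$ and
$|m|\leqslant M$. Put $a_{\theta,m}=(\theta+2\pi m)^{-1}$. We obtain
\begin{align*}
D_F(g)\,c_F(g)
&=\lim_{M\to\infty}\int_F\prod_{(\theta,m)\in\Sigma_M}s(ia_{\theta,m},E_\theta)\\
&=\lim_{M\to\infty}(-1)^k\int_F\prod_{(\theta,m)\in\Sigma_M}s(a_{\theta,m},E_\theta),
\end{align*}
because the integral is homogeneous of degree $2k$ in the numbers $a_{\theta,m}$.

Write $S=\int_F\prod_{j=1}^q s_{\alpha_j}(E_{\theta_j})$. For $M\geqslant 2k$, the pairs
$(\theta_j,-j)$ with $1\leqslant j\leqslant q$ are distinct elements of $\Sigma_M$. Apply
Proposition~\ref{proposition:Segre} to the family of bundles indexed by $\Sigma_M$, and to the
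multi-index that equals $\alpha_j$ at $(\theta_j,-j)$ and vanishes elsewhere. We have
$|a_{\theta_j,-j}|\geqslant(2\pi j)^{-1}$. Also $\prod_j j^{\alpha_j}\leqslant(2k)!$, since
all $\alpha_j$ are positive. Therefore
\[
D_F(g)\,c_F(g)\geqslant\frac{|S|}{(162n)^k(2\pi)^{2k}(2k)!}.
\]
It remains to note that $(2k)!\leqslant(2n)^{2k}$ and $162\cdot 16\pi^2<30^3$.
\end{proof}

\begin{corollary}\label{corollary:isolated}
If $P$ is an isolated fixed point of $g$, then $\det(1-g|_{T_PX})\geqslant(n+1)^{-1}$. The
number of such points is at most $4^n(n+1)$.
\end{corollary}

\begin{proof}
We have $c_P(g)=D_P(g)^{-1}\geqslant 4^{-n}$, and the other terms in
\eqref{equation:Lefschetz} are non-negative.
\end{proof}

\begin{remark}
The case $g=1$ is allowed in Theorem~\ref{theorem:local}. It says that the Segre numbers of
$T_X$ are at most $(n+1)(30n)^{3n}$ in absolute value. We do not use this below. For other
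positivity properties of characteristic numbers of hyperk\"ahler manifolds, see
\cite{HS,Jiang}.
\end{remark}

\section{Proof of main result}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $g\in G$ have order $N>1$, and let $F$ be an essential component of $\Fix(g)$. Write
$\dim F=2k$, so that $k\leqslant n-1$. Let $\lambda$ be an eigenvalue of $g$ on $N_F$, and let
$d$ be its order. We claim that $d\leqslant B(n)$.

The map $(\ZZ/N)^\times\to(\ZZ/d)^\times$ is surjective. So there is an integer $j$ coprime to
$N$ such that $\lambda^j=e^{2\pi i/d}$. The automorphisms $g$ and $g^j$ have the same fixed
locus and the same eigenbundles. Hence $F$ is an essential component of $\Fix(g^j)$. One pair
of eigenvalues of $g^j$ on $N_F$ is $e^{\pm2\pi i/d}$, so that
\[
D_F(g^j)\leqslant\Big(\frac{2\pi}{d}\Big)^2\,4^{n-k-1}.
\]
A non-zero Segre number has absolute value at least $1$. Thus Theorem~\ref{theorem:local}
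gives
\[
d^2\leqslant 4\pi^2(n+1)\,4^{n-k-1}(30n)^{3k}\leqslant B(n)^2,
\]
as claimed.

An isometry that fixes a point is determined by its differential there. So $N$ is the least
common multiple of the orders of at most $n$ pairs of eigenvalues. Hence $N\leqslant B(n)^n$,
and $N\leqslant B(n)$ if $N$ is a prime power. This proves~(\ref{main:1}).

Now let $P$ be a Sylow $p$-subgroup of $G$, and let $A$ be a maximal normal abelian subgroup
of $P$. Then $A$ is its own centralizer in $P$, so that $P/A$ embeds into $\Aut(A)$. Let $p^e$
be the exponent of $A$, and let $r$ be its rank. Then $|A|\leqslant p^{er}$ and
$|\Aut(A)|\leqslant|A|^r$. Since $r\leqslant 5n$ by Corollary~\ref{corollary:rank}, we get
\[
|P|\leqslant p^{er(r+1)}\leqslant(p^e)^{30n^2}.
\]
By~(\ref{main:1}), the number $p^e$ divides $\lfloor B(n)\rfloor!$. So $|P|$ divides $C(n)$
for every prime $p$, which proves~(\ref{main:2}).
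\end{proof}

\begin{remark}
Every abelian subgroup of $G$ has order at most $B(n)^{5n^2}$, by
Theorem~\ref{theorem:main}(\ref{main:1}) and Corollary~\ref{corollary:rank}. By a theorem of
Pyber \cite{Pyber}, a finite group $G$ has an abelian subgroup of order at least
$\exp(c\sqrt{\log|G|})$, where $c>0$ is an absolute constant. This improves
Theorem~\ref{theorem:main}(\ref{main:2}) for large $n$ to $\log|G|=O(n^6\log^2n)$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{corollary:Jordan}]
Suppose that $X$ is hyperk\"ahler. The action of $G$ on $\CC\sigma$ has cyclic image, and its
kernel has order at most $C(n)$. An element that maps to a generator of the image generates a
subgroup of index at most $C(n)$. This proves~(\ref{Jordan:1}).

In case~(\ref{Jordan:2}), the decomposition theorem \cite{Beauville1} gives a finite \'etale
cover
\[
\widetilde X=T\times Y_1\times\dots\times Y_m\longrightarrow X,
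\]
where $T$ is a complex torus and the $Y_j$ are hyperk\"ahler manifolds. Replacing $T$ by a
finite \'etale cover, we may assume that $\pi_1(\widetilde X)$ is a characteristic subgroup of
$\pi_1(X)$. Then the lifts of the elements of $G$ form a finite group
$\widetilde G\subset\Aut(\widetilde X)$ that surjects onto $G$. It is enough to prove the
assertion for $\widetilde G$.

Up to a permutation of the $Y_j$, every automorphism of $\widetilde X$ is a product of
automorphisms of the factors \cite[\S3]{Beauville2}. So a subgroup of index at most $m!$ in
$\widetilde G$ embeds into $G_0\times G_1\times\dots\times G_m$, where $G_0\subset\Aut(T)$ and
$G_j\subset\Aut(Y_j)$ are finite. The kernel of the action of $G_0$ on $H_1(T,\ZZ)$ consists
of translations, and its index is bounded in terms of $\dim T$ by Minkowski's theorem. The
groups $G_1,\dots,G_m$ have cyclic subgroups of bounded index by~(\ref{Jordan:1}). The product
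of these abelian subgroups cuts out the required subgroup of $\widetilde G$.
\end{proof}

\section{Automorphisms of prime order}

In this section we prove Theorem~\ref{theorem:primes}. Let $g$ be a symplectic automorphism of
prime order $p$ of a hyperk\"ahler manifold $X$ of dimension $2n$.

\subsection{Isolated fixed points}
Let $P$ be an isolated fixed point of $g$, and let $z_1^{\pm1},\dots,z_n^{\pm1}$ be the
eigenvalues of $g$ on $T_PX$. Replacing $g$ by a power, we may assume that
$z_1=e^{2\pi i/p}$. Put $m=\lceil n\log(2n)\rceil+1$. We may assume that $m\leqslant p$, since
otherwise there is nothing to prove. By Corollary~\ref{corollary:isolated} applied to
$g^{a-b}$, for distinct $a,b\in\{1,\dots,m\}$ we have
\[
\prod_{j=1}^n|z_j^a-z_j^b|\geqslant(n+1)^{-1/2}.
\]
Multiply these inequalities over all $m(m-1)$ ordered pairs $(a,b)$. For $j=1$ use
$|z_1^a-z_1^b|\leqslant 2\pi m/p$. For $j\geqslant 2$ use
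$\prod_{a\neq b}|z_j^a-z_j^b|\leqslant m^m$, which is Hadamard's inequality for the
Vandermonde determinant. We get
\[
(n+1)^{-1/2}\leqslant\frac{2\pi m}{p}\,m^{(n-1)/(m-1)}.
\]
Since $m\leqslant(2n)^2$, the last factor is at most $e^2$. As $2\pi e^2<47$, this proves
Theorem~\ref{theorem:primes}(\ref{primes:1}).

\subsection{Fourfolds}
Now suppose that $n=2$ and $p\geqslant 13$. We will derive a contradiction. Put
$\Gamma=(\ZZ/p)^\times/\{\pm1\}$, and for $a\in\Gamma$ put
\[
v_a=\frac{1}{4\sin^2(\pi a/p)}.
\]
Then $v_a>1/4$ and $\sum_{a\in\Gamma}v_a=(p^2-1)/24$.

\begin{lemma}
No surface in $\Fix(g)$ is essential.
\end{lemma}

\begin{proof}
Let $F$ be a surface in $\Fix(g)$. It is a K3 surface or a complex torus. Replacing $g$ by a
power, we may assume that $N_F=L\oplus L^{-1}$, where $L=E_\theta$ and $\theta=2\pi/p$. Put
$u=2-2\cos\theta$, so that $u<1/4$. The second derivative of $1/u$ with respect to $\theta$ is
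$(6-u)/u^2$. Hence
\[
c_F(g)=\frac{\chi(\OOO_F)}{u}-\frac{L^2}{2}\cdot\frac{6-u}{u^2}.
\]
We have $L^2\leqslant 0$ by Proposition~\ref{proposition:Segre}, and $c_F(g)\leqslant 3$ by
Theorem~\ref{theorem:local}. It follows that $\chi(\OOO_F)=0$ and $L^2=0$. So $F$ is a torus,
and all Segre numbers of $(F,g)$ vanish.
\end{proof}

Thus only isolated points contribute to the Lefschetz formulas for $\OOO_X$ and $\Omega_X^1$.
We say that such a point has \emph{type} $(a,b)$, where $a,b\in\Gamma$, if the eigenvalues of
$g$ at this point are $e^{\pm2\pi ia/p}$ and $e^{\pm2\pi ib/p}$. Let $\Lambda$ be the
alternating sum of the traces of $g$ on the spaces $H^{1,q}(X)$. The two formulas read
\begin{equation}\label{equation:fourfold}
3=\sum v_av_b,\qquad \Lambda=\sum(4v_av_b-v_a-v_b),
\end{equation}
where the sums are taken over the isolated fixed points.

\begin{lemma}\label{lemma:types}
One has $p\in\{13,17\}$, and every element of $\Gamma$ occurs exactly once among the entries
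of the types of the isolated fixed points.
\end{lemma}

\begin{proof}
First we check that $\Lambda$ is rational. We have $H^{1,0}=H^{1,4}=H^{3,0}=0$. Multiplication
by $\bar\sigma$ gives equivariant isomorphisms $H^{1,1}\simeq H^{1,3}$ and
$H^{2,1}\simeq H^{2,3}$. The trace on $H^{1,1}$ is the trace on $H^2(X,\QQ)$ minus $2$. Since
$H^{2,3}$ is dual to $H^{2,1}$, the trace on $H^{2,1}$ is real. So the trace on $H^{1,2}$ is
half the trace on $H^3(X,\QQ)$. Hence $\Lambda\in\QQ$, and \eqref{equation:fourfold} shows
that $\sum(v_a+v_b)$ is rational.

The numbers $v_a$ are linearly independent over $\QQ$. Indeed, the Galois group acts on them
by translations of $\Gamma$, so a linear relation would make the matrix
$(v_{ab})_{a,b\in\Gamma}$ singular. Up to sign, its determinant is the product of the sums
$\sum_a\psi(a)v_a$ over the characters $\psi$ of $\Gamma$. By the partial fraction expansion
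of $1/\sin^2$, such a sum equals $p^2L(2,\psi)/4\pi^2$, where $L$ is the Dirichlet series
modulo $p$. This number is not zero.

Since $\sum_{a\in\Gamma}v_a$ is a non-zero rational number, all elements of $\Gamma$ therefore
occur the same number $t\geqslant 1$ of times. So there are $t(p-1)/4$ isolated fixed points.
From $(v_a-\frac14)(v_b-\frac14)>0$ and \eqref{equation:fourfold}, we get
\[
3>t\Big(\frac{p^2-1}{96}-\frac{p-1}{64}\Big).
\]
The expression in brackets equals $25/16$ for $p=13$, equals $11/4$ for $p=17$, and exceeds
$3$ for $p\geqslant 19$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:primes}\textup{(\ref{primes:2})}]
Call $r=b/a$ the \emph{ratio} of a point of type $(a,b)$. It is defined up to inversion in
$\Gamma$, and $r\neq 1$ by Lemma~\ref{lemma:types}. Corollary~\ref{corollary:isolated},
applied to the powers of $g$, gives $v_1v_r\leqslant 3$ and $v_1v_{1/r}\leqslant 3$. Put
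$W(r)=\sum_{c\in\Gamma}v_cv_{rc}$. Summing the first equality in \eqref{equation:fourfold}
over its Galois conjugates, we obtain
\begin{equation}\label{equation:average}
\sum W(r)=\frac{3(p-1)}{2},
\end{equation}
where the sum is taken over the $(p-1)/4$ isolated fixed points. To three decimal places, the
numbers $v_a$ are as follows.
\[
\begin{array}{c|cccccccc}
a&1&2&3&4&5&6&7&8\\ \hline
p=13&4.365&1.158&0.569&0.369&0.286&0.254&&\\
p=17&7.404&1.916&0.902&0.551&0.393&0.312&0.270&0.252
\end{array}
\]

Let $p=13$. Up to inversion, the ratio is $2$, $3$ or $5$. The first value is excluded,
because $v_1v_2>3$. The table gives $W(3)<6$ and $W(5)<6$. So the three terms in
\eqref{equation:average} cannot add up to $18$.

Let $p=17$. Up to inversion, the ratio is $2$, $3$, $4$ or $5$. The first three values are
excluded, because $v_1v_r>3$ for them. The table gives $W(5)>v_1v_5+v_7v_1+v_3v_2>6$. So the
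four terms in \eqref{equation:average} cannot add up to $24$.
\end{proof}

\end{document}
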